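# The motivic Galois groups of Bessel moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Broadhurst and Roberts conjectured that the motive whose periods are the Bessel moments $\int_0^\infty I_0^iK_0^{k-i}t^{2j-1}dt$ has the full orthogonal or symplectic similitude group as its motivic Galois group. We prove this for every $k$. It follows that the Broadhurst–Roberts quadratic relations generate all motivic relations among the periods of this motive.

## 1. Introduction

Put $k'=\lfloor (k-1)/2\rfloor$. Fresán, Sabbah and Yu [FSY1] attached to the $k$-th symmetric power moments of Kloosterman sums a Nori motive $M_k$ over $\mathbb Q$. It is pure of weight $k+1$. Its rank is $d=k'$ if $4\nmid k$, and $d=k'-1$ if $4\mid k$. It carries a perfect pairing $M_k\otimes M_k\to\mathbb Q(-k-1)$, symmetric for odd $k$ and alternating for even $k$.

In [FSY2] they computed its period matrix $\mathsf P_k$. For $4\nmid k$ the entries are, up to rational factors,
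$$(\pi\sqrt{-1})^i\int_0^\infty I_0(t)^iK_0(t)^{k-i}t^{2j-1}\,dt\qquad(1\le i,j\le k'),$$
and for $4\mid k$ they are explicit linear combinations of these numbers. From the pairing they deduced quadratic relations of the form conjectured in [BR],
$$\mathsf P_k\,\mathsf S_k^{-1}\,{}^t\mathsf P_k=(-2\pi\sqrt{-1})^{k+1}\,\mathsf B_k, \tag{1}$$
with explicit rational matrices $\mathsf S_k,\mathsf B_k$. Zhou [Zh] obtained such relations by another method.

This leaves the question of whether there are further relations. It is governed by the motivic Galois group $G_k$ of $M_k$. The pairing gives $G_k\subset\mathrm{GO}_d$ or $G_k\subset \mathrm{GSp}_d$, and Broadhurst and Roberts conjectured equality (see [FSY2, §1]).

For $k\le 8$ equality follows from the modularity theorems of Livné, Peters–Top–van der Vlugt, Hulek–Spandaw–van Geemen–van Straten, Yun and Vincent (see [FSY1, Table 1]). Individual further cases can be tested by computing Frobenius polynomials. For general $k$, the Hodge numbers, the ramification at odd primes and potential automorphy are known [FSY1]. To my knowledge, even the irreducibility of $M_k$ had not been proved for infinitely many $k$.

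**Theorem 1.** *Suppose $M_k\neq0$, that is, $k=3$ or $k\ge5$. Then $G_k=\mathrm{GO}_d$ if $k$ is odd, and $G_k=\mathrm{GSp}_d$ if $k$ is even.*

**Corollary 2.** *The algebra of formal periods of the Tannakian category generated by $M_k$ is*
$$\mathbb Q[X_{ij},\mu^{\pm1}]\big/\bigl(X\,\mathsf S_k^{-1}\,{}^tX-\mu\,\mathsf B_k\bigr).$$
*Thus (1) generates all motivic relations among the entries of $\mathsf P_k$ and $(2\pi\sqrt{-1})^{\pm(k+1)}$. It generates all algebraic relations among them if and only if Grothendieck's period conjecture holds for $M_k$.*

There are also no motivic relations linking different values of $k$, in the following sense.

**Corollary 3.** *Let $e_k=d(d-1)/2$ for odd $k$ and $e_k=d(d+1)/2$ for even $k$. For any nonempty finite set $\Sigma$ of integers as in Theorem 1, the motivic Galois group of $\bigoplus_{k\in\Sigma}M_k$ has dimension $1+\sum_{k\in\Sigma}e_k$.*

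These results are unconditional. We prove no transcendence statement, and we do not determine the Mumford–Tate group or the $\ell$-adic monodromy groups.

**Method.** The main difficulty is irreducibility. The Hodge numbers are $0$ or $1$, so a decomposition of $M_k$ partitions its Hodge weights. We rule out every partition by comparing the Hodge filtration with crystalline Frobenius at several primes $p\le k$.

Several ideas have antecedents. Transporting a vertex of a Newton polygon between congruent weights (§4) follows Liu, Wan and Xiao [LWX]. Lemma 6 is an argument in the style of Fontaine–Laffaille theory. The link between weights differing by $p$ (§7) is analogous to Petrov's non-semisimple Sen operators [Pe]. The use of several primes and of prime gaps goes back to Schur's irreducibility theorems.

## 2. Setting and known results

We write $\operatorname{ord}$ for the $p$-adic valuation, and put $r=\lfloor(k-1)/4\rfloor$. Scalars are extended to $\overline{\mathbb Q}$ or $\overline{\mathbb Q}_p$ without comment.

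### 2.1. De Rham cohomology

Let
$$R=\mathbb Z[z,x_1,x_1',\dots,x_k,x_k']/(x_ix_i'-z),\qquad f=\sum_i(x_i+x_i'),$$
graded by $\deg x_i=\deg x_i'=1$ and $\deg z=2$. An element of $R$ is *symmetric* if it is invariant under permutations of the indices.

The Kloosterman module $\mathcal V=\mathbb Z[z]v_0\oplus\mathbb Z[z]v_1$ is the quotient of $\mathbb Z[x,x']$ in which $1=v_0$, $x=v_1$, $x'^s=x^s$ and $x^{s+1}=zx^{s-1}-sx^s$. Put $S=\operatorname{Sym}^k\mathcal V$. Write $v^a$ for $v_0^{k-a}v_1^a$ and give it degree $a$. The natural map $R\to S$ does not increase degrees. The connection on $S$ is
$$\nabla=z\partial_z+kv+(z-v^2)\partial_v .$$

Let $H=S_{\mathbb Q}/\nabla S_{\mathbb Q}$, and let $\omega_j$ be the class of $z^j$. The space $H$ is a quotient of the top de Rham cohomology of $(\mathbb G_m^{k+1},d+df)$. Euler's identity therefore gives
$$fh=-mh\ \text{ in }H\qquad(h\in R\text{ homogeneous of degree }m).\tag{2}$$
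An element of $S$ of degree $\le m$ reduces in $H$ to a rational combination of the $\omega_j$ with $2j\le m$. Modulo terms of lower degree,
$$z^{j-l}v^{2l}\equiv(-1)^l\frac{1\cdot3\cdots(2l-1)}{(k-1)(k-3)\cdots(k-2l+1)}\,\omega_j.\tag{3}$$

The following facts are from [FSY1, Thm 1.8] and [FSY2, §3]. The classes $\omega_0,\dots,\omega_{k'}$ are a basis of $H$. The de Rham realization $D$ of $M_k$ is contained in $\langle\omega_1,\dots,\omega_{k'}\rangle$, with equality unless $4\mid k$.

Call $m$ a *level* if $\operatorname{gr}_F^{k+1-m}D\ne0$. These graded pieces have dimension one.

* For odd $k$ the levels are $2,4,\dots,k-1$.
* For even $k$ they are $2j$ and $k+1-2j$ for $1\le j\le r$.

Whenever $2j$ is a level, $F^{k+1-2j}D=\langle\omega_1,\dots,\omega_j\rangle$.

### 2.2. Expansions at infinity and the pairing

Put $z=t^2/4$ and
$$\hat I(t)=\sum_{n\ge0}\frac{((2n-1)!!)^2}{8^n\,n!}\,t^{-n}\in\mathbb Z[\tfrac12][[t^{-1}]],\qquad \hat K(t)=\hat I(-t).$$
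Define new variables $e_\pm$ by
$$v_0=t^{-1/2}(\hat I e_++\hat Ke_-),\qquad v_1=\tfrac12(t\partial_t+t)(t^{-1/2}\hat I)\,e_++\tfrac12(t\partial_t-t)(t^{-1/2}\hat K)\,e_- .$$
This substitution has determinant $-1$, by the Wronskian relation. Under it, $x^s$ and $x'^s$ become the usual asymptotic expansions
$$(t/2)^st^{-1/2}\Bigl[\Bigl(1-\frac{4s^2-1}{8t}+\cdots\Bigr)e_++(-1)^s\Bigl(1+\frac{4s^2-1}{8t}+\cdots\Bigr)e_-\Bigr].\tag{4}$$

For $h$ in $S$ or $R$, write $h=\sum_a[h]_a\,e_+^ae_-^{k-a}$. If $\deg h\le m$, then $[h]_a\in t^{m-k/2}\mathbb Z[\frac12][[t^{-1}]]$. If $h\in R$ is symmetric, then $[h]_a$ is divisible by $\binom ka$. Put
$$c_a=2a-k,\qquad u_a=t^{-k/2}\hat I^a\hat K^{k-a}.$$
Then $[1]_a=\binom kau_a$ and $[\nabla h]_a=\frac12(t\partial_t+c_at)[h]_a$. Evaluating $h$ at $(v_0,v_1)=(0,1)$ gives
$$\sum_a(-1)^au_a[h]_{k-a}=\text{the coefficient of }v^k\text{ in }h.\tag{5}$$

Let $x\in D$ be the class of a polynomial $x(z)$ of degree $\le k'$. Let $\xi_a\in t^{k/2}\overline{\mathbb Q}_p((t^{-1}))$ be the solution of
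$$(t\partial_t+c_at)\,\xi_a=x(z)u_a .$$
If $c_a=0$, a solution exists because $x\in D$, and we take the one with no constant term. Define
$$\lambda_x(h)=\text{constant term of }\sum_a(-1)^a\xi_a[h]_{k-a}.\tag{6}$$
By (5), $\lambda_x$ kills $\nabla S$, so it is a functional on $H$. By [FSY2, §3.2], the motivic pairing on $D$ is a nonzero constant multiple of $\langle x,h\rangle:=\lambda_x(h)$.

### 2.3. Dwork's operator

Let $p$ be odd, and let $\tilde R,\tilde S$ be the $p$-adic completions of $R,S$. Let $\psi_0$ send a monomial to its $p$-th root if it is a $p$-th power, and to $0$ otherwise. Put $\psi=(-p)^{\deg}\circ\psi_0$, and
$$U=\psi\circ\prod_x\exp(x+x^p/p),$$
where $x$ runs over the $2k$ variables $x_i,x_i'$. This is Dwork's operator, with his constant $\varpi=(-p)^{1/(p-1)}$ absorbed into the variables.

Let $E(x)=\exp\sum_{i\ge0} x^{p^i}/p^i\in\mathbb Z_p[[x]]$ be the Artin–Hasse series. Since $\psi\bigl(g(-x^p/p)h\bigr)=g(x)\psi(h)$, we have for $h\in\tilde R$
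$$Uh=\rho\sum_{m\ge0}(-p)^mh^{(m)},\qquad \rho=\prod_x\exp\sum_{i\ge1}p^{\,p^i-i-1}x^{p^i}\equiv1\pmod{p^{p-2}}.\tag{7}$$
Here $h^{(m)}$ is the part of degree $m$ of $\psi_0\bigl(h\prod_xE(x)\bigr)$, and it is integral. It is symmetric if $h$ is, and divisible by $z$ if $h$ is.

We use the following results of Dwork, Robba and Fu–Wan ([Dw], [Ro], [FSY1, §§1, 5]). The operator $U$ induces a compact operator on $\tilde S$, and $U\nabla=p\nabla U$. Let $S^\dagger$ be the module of sections that overconverge on $|z|\le|\varpi|^2$. Then $H_{\rm rig}=S^\dagger/\nabla S^\dagger$ is the rigid cohomology of $\operatorname{Sym}^k\mathrm{Kl}_2$ on $\mathbb G_m/\mathbb F_p$. On it, $U=p^{k+1}\varphi^{-1}$, where $\varphi$ is Frobenius. The map $\mathrm{sp}\colon H\to H_{\rm rig}$ is onto, and the image of $\tilde S$ is a lattice. The $L$-function of $\operatorname{Sym}^k\mathrm{Kl}_2$ is
$$Z_k(T)=\det(1-TU\mid H_{\rm rig})=\frac{\det(1-TU\mid\tilde S)}{\det(1-pTU\mid\tilde S)}\in\mathbb Z[T].\tag{8}$$

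Its degree is $k'+1-\nu$, where $\nu=\lfloor k/2p\rfloor$ for even $k$ and $\nu=\lfloor k/2p+1/2\rfloor$ for odd $k$. For odd $k<p$, the polynomial $Z_k(T)/(1-T)$ is pure of weight $k+1$.

### 2.4. Local monodromy

Regard $G=G_k$ as a subgroup of $\mathrm{GL}(D)$ over $\overline{\mathbb Q}$. It is reductive because $M_k$ is pure [HM, Ch. 10]. It contains the scalars and a cocharacter that splits the Hodge filtration.

For each $p$, Fontaine's functor $D_{\rm pst}$ gives a Weil–Deligne representation on $D\otimes\overline{\mathbb Q}_p$. The $p$-adic comparison isomorphisms are functorial and multiplicative on Nori motives [Be, DN]. Hence the Weil group acts through $G$, and the monodromy operator $\mathcal N$ lies in $\operatorname{Lie}G$. We use two cases.

* **(O)** If $k$ is odd and $p$ is an odd prime with $k/3<p\le k$, then $\nu=1$ and inertia acts through a reflection.
* **(E)** If $k$ is even and $p$ is odd, inertia acts trivially, $\mathcal N$ has rank $\nu$, and the monodromy filtration is pure of weight $k+1$.

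For $\ell$-adic cohomology with $\ell\neq p$ these are [FSY1, Thms 5.8 and 5.17]. They hold for $\ell=p$ because the compatible system is strictly pure [PT, Cor. 2.2]. That result concerns semisimplifications, but it suffices, since purity is stable under extensions.

The map $\mathrm{sp}\colon D\to H_{\rm rig}$ is a morphism of Weil–Deligne representations, where the target has trivial inertia action and $\mathcal N=0$. To see this, let $g=\sum(y_i+y_i^{-1})$, let $\mathcal K=\{g=0\}\subset\mathbb G_m^k$, and let $Y$ be the complement of $\mathcal K$. By [FSY1, Thm 3.8], $D$ is the lowest-weight part of an isotypic component of
$$H^{k+1}_{\mathcal K}(\mathbb G_m^k)=H^k(Y)/H^k(\mathbb G_m^k).$$
Dwork's isomorphism identifies this space with the twisted cohomology of $(\mathbb A^1\times\mathbb G_m^k,tg)$. It does so both algebraically and in rigid cohomology, compatibly with Frobenius [BB].

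It therefore suffices to consider specialization for the smooth affine $\mathbb Z_p$-scheme $Y$. Here $D_{\rm pst}$ is algebraic Hyodo–Kato cohomology [Be], which agrees with that of $Y^{\rm an}$ [Sh, Thm 1.4]. Specialization is restriction to the dagger affinoid $Y^\dagger\subset Y^{\rm an}$. It is equivariant by functoriality of overconvergent Hyodo–Kato cohomology [CN], which on $Y^\dagger$ is the rigid cohomology of $Y_{\mathbb F_p}$.

Let $W\subset D$ be the $(-1)$-eigenline of inertia in case (O), and the image of $\mathcal N$ in case (E). It is killed by $\mathrm{sp}$ and has dimension $\nu$. Hence
$$W=\ker(\mathrm{sp}\colon H\to H_{\rm rig}).\tag{9}$$
We also write $U$ for the element $p^{k+1}\varphi^{-1}$ of $G(\overline{\mathbb Q}_p)$, where $\varphi$ is a lift of geometric Frobenius. It is a similitude with multiplier $p^{k+1}$.

### 2.5. Primes

There is a prime in $(x,6x/5)$ for $x\ge25$ [Na], and one in $(x,9x/8]$ for $x\ge48$ [Br].

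## 3. Reduction to a statement about levels

The algebra $\operatorname{End}_{G^0}(D)$ commutes with the Hodge cocharacter, whose weight spaces are lines. So it is diagonal. It is also stable under taking adjoints.

Call the images of its minimal self-adjoint idempotents *blocks*. Then $D$ is the orthogonal direct sum of the blocks, compatibly with the Hodge filtration, and $G$ permutes the blocks. Each level belongs to exactly one block, and $m$ and $k+1-m$ belong to the same one. Let $A$ be the block of level $2$, so that $\omega_1\in A$.

The block projectors preserve $W$. In case (E) they commute with $\mathcal N$. In case (O), a reflection can exchange two blocks only if both are lines. That is impossible, since both would have level $(k+1)/2$.

**Proposition 4.** *$A=D$.*

*Proof that Proposition 4 implies Theorem 1.* For $k=3$ we have $d=1$ and $G=\mathbb G_m$. Let $k\ge5$. By Bertrand's postulate and §2.4, $G$ contains a reflection if $k$ is odd. If $k$ is even, $G^0$ contains a transvection $\exp\mathcal N$.

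For $k=5$, the scalars, the Hodge cocharacter and a reflection generate $\mathrm{GO}_2$.

Let $k\ge6$, and suppose $D$ is reducible under $G^0$. As there is only one block, $D=D_1\oplus D_2$ with $D_1,D_2$ irreducible and totally isotropic. If an isometry $\gamma$ preserves both, then $\gamma-1$ has even rank. If it exchanges them, then $\gamma-1$ has rank at least $d/2$. The transvection preserves both, so $k$ is odd. The reflection then forces $d=2$, that is, $k=5$. Hence $G^0$ is irreducible.

Now apply the theorem of Kazhdan–Margulis, Gabber and Beukers–Heckman [Ka, Ch. 1]: an irreducible semisimple Lie subalgebra of $\operatorname{End}(D)$ normalized by a pseudo-reflection is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$. So $G$ contains $\mathrm{SO}_d$ or $\mathrm{Sp}_d$. Together with the scalars, and a reflection when $k$ is odd, this generates the full similitude group. ∎

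Sections 4–8 prove Proposition 4.

## 4. The small slopes

In this section $p\ge5$, and the least positive residue $k_1$ of $k$ modulo $p$ is odd and less than $p$. Write $k_1=2n+1$, so that $2n+1\le p-2$. Let $\Lambda\subset H_{\rm rig}$ be the image of the symmetric elements of $\tilde R$. It is a $U$-stable lattice.

**Lemma 5.** *The $n+1$ smallest slopes of $U$ on $H_{\rm rig}$ are strictly smaller than the others. Let $\mathrm{pr}$ be the corresponding spectral projector, and put $y_j=\mathrm{pr}(\omega_j)$. Then*
$$\mathrm{pr}\,\Lambda=\bigoplus_{j=0}^n\mathbb Z_py_j\subset\Lambda,\qquad U(\mathrm{pr}\,\Lambda)=\bigoplus_{j=0}^np^{2j}\mathbb Z_py_j .$$

*Proof. Step 1: a congruence for a coefficient of $Z_k$.* Let $S_{\le m}\subset\tilde S$ be the part of degree $\le m$, and let $L=\bigoplus_{j\le n}\mathbb Z_pz^j$. The numbers $k-a$ are units for $0\le a\le2n-1$. Hence
$$S_{\le2n}=\nabla S_{\le2n-1}\oplus L.\tag{10}$$

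Let $Q^1$ be the closed span of $L$ and the monomials of degree $>2n$, and let $Q^0=\nabla^{-1}Q^1$. The complex $\tilde S\to\tilde S$ is the direct sum of $Q^0\to Q^1$ and the contractible finite complex $S_{\le2n-1}\to\nabla S_{\le 2n-1}$. Compress the chain map $(pU,U)$ to a chain map $(U_0,U_1)$ of $Q^\bullet$. This changes it by a homotopy of finite rank, so (8) gives
$$Z_k(T)=\det(1-TU_1)/\det(1-TU_0).$$

By (7), the row of $U_1$ indexed by $z^i$ is divisible by $p^{2i}$ for $i\le n$. The other rows of $U_1$, and all of $U_0$, are divisible by $p^{2n+1}$. Put $C(k)=\bigl(p^{-2i}(U_1)_{ij}\bigr)_{0\le i,j\le n}$. The coefficient of $T^{n+1}$ in $Z_k$ is then congruent to $\pm p^{n(n+1)}\det C(k)$ modulo $p^{n(n+1)+1}$.

*Step 2: $\det C(k)$ is a unit.* The polynomial $Z_{k_1}$ has degree $n+1$. By purity, its leading coefficient is $\pm p^{n(n+1)}$. So $\det C(k_1)$ is a unit.

Modulo $p$, the entry $C(k)_{ij}$ is computed from $(z^j)^{(2i)}$ in (7), by keeping only the terms of top degree in $S$ and applying (3). The top-degree term of $x^s$ or $x'^s$ in $\mathcal V$ is $z^{\lfloor s/2\rfloor}v_{s\bmod2}$. So the series to which we apply (3) has the form
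$$\psi_z\bigl(z^j(\alpha(z)+\beta(z)v)^k\bigr).$$
Here $\psi_z$ is $\psi_0$ in the variable $z$ alone, the series $\alpha,\beta\in\mathbb Z_p[[z]]$ do not depend on $k$, and $\alpha(0)=1$.

Write $k=k_1+sp$. Modulo $(p,v^p)$, the series equals
$$\alpha(z)^s\,\psi_z\bigl(z^j(\alpha+\beta v)^{k_1}\bigr).$$
In degrees $\le2n$, rule (3) commutes with multiplication by $z$, and its reduction modulo $p$ depends only on $k\bmod p$. Thus $C(k)$ is congruent to a unipotent matrix times $C(k_1)$.

*Step 3.* By (7) and (10),
$$U\Lambda\subset\sum_{j\le n}p^{2j}\mathbb Z_p\omega_j+p^{2n+1}\Lambda.\tag{11}$$
So $p^{-n(n+1)}\bigwedge^{n+1}U$ preserves $\bigwedge^{n+1}\Lambda$, and modulo $p$ its image lies in the span of $\omega_0\wedge\dots\wedge\omega_n$. Its trace is a unit by Steps 1 and 2. It therefore has exactly one unit eigenvalue, which proves the assertion on slopes.

Its unit-root projector is $\bigwedge^{n+1}\mathrm{pr}$. This projector is integral, and modulo $p$ it fixes the nonzero vector $\omega_0\wedge\dots\wedge\omega_n$. Hence $y_0\wedge\dots\wedge y_n$ generates the top exterior powers of both $\mathrm{pr}\,\Lambda$ and $\Lambda\cap\operatorname{im}\mathrm{pr}$. This gives the first formula.

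Applying $\mathrm{pr}$ to (11) gives one inclusion in the second formula. Equality follows by comparing determinants. ∎

**Lemma 6.** *Suppose in addition that $k>p$ and that we are in case (O) or (E). For $1\le j\le n$, the block of level $2j$ contains a vector $\omega_j+\sum_{1\le i<j}a_i\omega_i$ with all $\operatorname{ord}a_i\ge0$.*

*Proof.* We have $k>2k_1$, so $n\le r$. A block projector $e$ preserves the Hodge filtration. It therefore acts on $\omega_1,\dots,\omega_n$ by an upper triangular matrix with diagonal entries $0$ or $1$.

The projector acts on $D/W\subset H_{\rm rig}$ and commutes with a power of $U$, hence with $\mathrm{pr}$. So it acts on $y_1,\dots,y_n$ by the same matrix. On these vectors $U$ has matrix $\Delta C$ by Lemma 5, where $\Delta=\operatorname{diag}(p^{2j})$ and $C\in\mathrm{GL}_n(\mathbb Z_p)$. In the sup norm,
$$\|U^{-1}eU\|=\|\Delta^{-1}e\Delta\|\le\max(1,\;p^{-2}\|e\|).$$
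Conjugation by $U$ permutes the finitely many block projectors. So all of them have norm at most $1$. Take $e\omega_j$, where $e$ is the projector onto the block of level $2j$. ∎

## 5. Vanishing cycles

Assume case (O) or (E). Let $c=c_a$ be a positive multiple of $p$. Let $(g_N)_{N\in k/2+\mathbb Z}$ be a nonzero rational solution of
$$(N+1)g_{N+1}=cg_N.$$
For even $k$ we take $g_N=c^N/N!$, with $g_N=0$ for $N<0$. In all cases $g_N\to0$ $p$-adically as $N\to\infty$.

For $x\in D$, write $x(z)u_a=\sum_N\zeta_Nt^{-N}$, and put $\delta_a(x)=\sum_Ng_N\zeta_N$.

**Lemma 7.** *The functional $\delta_a$ vanishes on $W^\perp$.*

*Proof.* Let $x\in W^\perp$. By (9), $\lambda_x$ factors through $H_{\rm rig}$, so it is $p$-adically bounded on $S$.

For each $b$, the series $\sum_{a}(-1)^{a}\xi_{a}[v^b]_{k-a}$ is invariant under $t\mapsto-t$. Its coefficient of $z^{-l}$ is $\lambda_x(z^lv^b)$ for $l\ge0$. So it has bounded coefficients. The matrix $([v^b]_{a})$ is $p$-integral with determinant $\pm1$. Hence each $\xi_a=\sum\xi_{a,N}t^{-N}$ has bounded coefficients.

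The equation defining $\xi_a$ says that $\zeta_N=c\,\xi_{a,N+1}-N\xi_{a,N}$. Therefore
$$g_N\zeta_N=(N+1)g_{N+1}\xi_{a,N+1}-Ng_N\xi_{a,N},$$
and the sum telescopes to $0$. ∎

Write $\hat I^a\hat K^{k-a}=\sum_n\eta_nt^{-n}$. Then $\eta_n\in\mathbb Z_p$, $\eta_0=1$ and $\eta_1=c/8$. For $1\le j\le r$,
$$\delta_a(\omega_j)=4^{-j}g_N\sum_{n\ge0}\frac{\eta_n\,c^n}{(N+1)\cdots(N+n)},\qquad N=\frac k2-2j>0.\tag{12}$$
We will use the standard bound
$$\operatorname{ord}\bigl((N+1)\cdots(N+n)\bigr)\le\operatorname{ord}\bigl((n-1)!\bigr)+\max_{1\le i\le n}\operatorname{ord}(N+i).\tag{13}$$

**Proposition 8.** *Let $p\ge5$ and suppose $\nu=1$. Then $W\subset A$. If moreover $k\equiv k_1\pmod p$ with $k_1$ odd and $0<k_1<p$, then every level less than $k_1$ belongs to $A$.*

*Proof.* Here $k<4p$. Take $c=p$ for odd $k$ and $c=2p$ for even $k$.

In (12) we have $2N+2n<4p-4+2n$. For $n\le4$ this is less than $p^2$, so the denominator has valuation at most $1$. For $n\ge5$, its valuation is at most $(n-1)/4+\log_p(4p+2n)<n$, by (13). As $p\mid\eta_1$, every term with $n\ge1$ has positive valuation.

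Hence $\operatorname{ord}\delta_a(\omega_j)=\operatorname{ord}g_{k/2-2j}$. The same bound gives $\operatorname{ord}(g_{N+2}/g_N)>0$, so
$$\infty>\operatorname{ord}\delta_a(\omega_1)>\operatorname{ord}\delta_a(\omega_2)>\dots>\operatorname{ord}\delta_a(\omega_r).$$

The line $W$ lies in a single block. By Lemma 7, $\delta_a$ kills all the other blocks. But $\delta_a$ is nonzero on $\omega_1$, and on each vector supplied by Lemma 6. ∎

## 6. Odd $k$

Let $k\ge5$ be odd. Let $p$ be the largest prime $\le k$, and put $k_0=k-p$. Then $k_0$ is even and $k<2p$.

*Every level $\le k_0$ belongs to $A$.* This is clear if $k_0\le2$. Otherwise, by Proposition 8, it suffices to find a prime $q>k/3$ with $k-2q>k_0$. For $k\ge75$, §2.5 gives $q<2k/5$ and $p>5k/6$, which is enough. The remaining cases are $k=27,35,51,57,65$, all with $k_0=4$. For these, take $q=11,13,19,23,23$ respectively.

Now work at $p$, and suppose $B=A^\perp$ is nonzero. By symmetry, its levels $m$ satisfy
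$$k_0+2\le m\le p-1.$$
Since $W\subset A$, both $A$ and $B$ are $U$-stable, and $B=D/A$ is a quotient of $\mathrm{sp}(D)$. The operator $U$ is a similitude of $B$ with multiplier $p^{k+1}$. Hence
$$\operatorname{ord}\det(U\mid B)=\frac{k+1}2\dim B=\sum_{m\text{ a level of }B}m.\tag{14}$$

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$ over which $B$ is defined. The image of $z\tilde S\otimes\mathcal O$ is a $U$-stable lattice in $B$. Choose a basis $(\lambda_m)$ of the dual lattice adapted to the Hodge filtration. It is indexed by the levels of $B$, and $\lambda_m(\omega_j)=0$ for $2j<m$. Thus $\lambda_m$ kills all elements of $zS$ of degree $<m$.

**Claim.** *On elements of $zS$ of degree $m$, the functional $\lambda_m$ takes values in $p\mathcal O$.*

The denominators in (3) are products of positive even numbers less than $2p$, so they are units. It therefore suffices to treat $z^{m/2}$. Put $s_0=k_0/2$ and
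$$I_s=\lambda_m\bigl(z^{m/2-s}(z-v^2)^s\bigr)\qquad(0\le s\le s_0).$$
For $s<s_0$, applying $\lambda_m$ to $\nabla\bigl(z^{m/2-s-1}v(z-v^2)^s\bigr)$ gives
$$(k-2s)I_s=(k-2s-1)I_{s+1}.$$
Both coefficients lie strictly between $p$ and $2p$. So $I_0$ is a unit multiple of $I_{s_0}$.

Next let $h=z^l(z-v^2)^{s_0}$, where $l=m/2-s_0\ge1$. Then
$$\nabla h=lh+s_0z^{l+1}(z-v^2)^{s_0-1}+p\,vh.$$
Hence $\bigl(l+s_0\frac{p+1}{p+2}\bigr)I_{s_0}\in p\mathcal O$. The coefficient is congruent to $(m-s_0)/2$ modulo $p$, and so is a unit. This proves the claim.

For $h\in z\tilde R$, the sum in (7) starts in degree $2$. So replacing $\rho$ by $1$ changes $Uh$ by an element of $p^pz\tilde R$. Since $m+1\le p$, the claim shows that $\lambda_m\circ U$ is divisible by $p^{m+1}$. Therefore $\operatorname{ord}\det(U\mid B)\ge\sum(m+1)$, contradicting (14).

This proves Proposition 4 for odd $k$.

## 7. Even $k$: primes of good reduction

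For $k=6,8$ the only levels are $2$ and $k-1$, so $A=D$. From now on $k\ge10$ is even.

**Proposition 9.** *Let $p$ be a prime with $k/2<p<k$. If $m,m'$ are positive even integers with $m+m'=k+1-p$, then $m$ and $m'$ are levels of the same block.*

*Proof.* Here $p\ge7$ and $\nu=0$, so $H=H_{\rm rig}$. Section 4 applies with $k_1=k-p=2n+1$. We will show that, for $i,j\ge1$,
$$\operatorname{ord}\langle\omega_i,y_j\rangle=p-1\ \text{ if }i+j=n+1,\qquad \operatorname{ord}\langle\omega_i,y_j\rangle\ge p\ \text{ if }i+j\le n.\tag{15}$$

This suffices. Indeed, let $i+j=n+1$, and let $w_i,w_j$ be the vectors given by Lemma 6 for the levels $2i,2j$. By (15), $\langle w_i,\mathrm{pr}\,w_j\rangle$ has valuation $p-1$, so it is nonzero. Since $\mathrm{pr}$ preserves each block and distinct blocks are orthogonal, the two blocks coincide.

To prove (15), put $\lambda=\lambda_{\omega_i}$ and $\mu=k+1-2i$. Then $\mu\le2p-3$.

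*Step 1: bounds for $\lambda$.* For $a\ne k/2$, the number $c_a$ is a unit. So $\xi_a$ is $p$-integral, with leading term $4^{-i}c_a^{-1}t^{2i-k/2-1}$.

The series $\xi_{k/2}$ is obtained from an integral series by dividing the coefficient of $t^{-N}$ by $-N$. Its leading term is $4^{-i}(2i-k/2)^{-1}t^{2i-k/2}$, and $0<k/2-2i<p$. Also $\operatorname{ord}\binom k{k/2}=1$.

So for symmetric homogeneous $h\in\tilde R$ of degree $m\geq1$, formula (6) gives
$$\lambda(h)=0\ \ (m\le\mu-2),\qquad \lambda(h)\in p\mathbb Z_p\ \ (m=\mu-1),\qquad \operatorname{ord}\lambda(h)\ge\min(0,1-\lfloor\log_pm\rfloor).\tag{16}$$
In particular, $p^m\lambda(h)\in p^\mu\mathbb Z_p$ for all $m\ge1$.

*Step 2: multiplication by $X=\sum_l(x_l^p+x_l'^p)$.* Let $h$ be homogeneous of degree $m$, and let $\bar h_a$ be the coefficient of $t^{m-k/2}$ in $[h]_a$. By (4), multiplying a monomial in $x,x'$ by $x^p+x'^p$ multiplies its $e_\pm$-component by
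$$(t/2)^p\bigl(\pm2-p^2t^{-1}+O(t^{-2})\bigr).$$
Summing over the $k$ indices gives
$$[Xh]_a=(t/2)^p\Bigl((2c_a-kp^2t^{-1})[h]_a+O(t^{m-k/2-2})\Bigr).$$
It follows that $\lambda(Xh)=0$ if $m+p<\mu$.

Let $m+p=\mu$. As $m<k$, identity (5) gives $\sum_a(-1)^a\bar h_{k-a}=0$. Using also $c_{k-a}=-c_a$, we obtain
$$\lambda(Xh)=(-1)^{k/2}\,2^{-2i-p}\Bigl(2+\frac{kp^2}{k/2-2i}\Bigr)\bar h_{k/2}.$$

The functional $h\mapsto\bar h_{k/2}$ on $S_{\le m}$ kills $S_{\le m-1}$ and $\nabla S_{\le m-1}$. Hence $\bar h_{k/2}=2^{-m}\binom k{k/2}\kappa(h)$, where $\kappa(h)$ is the coefficient of $\omega_{m/2}$ in the class of $h$. Since $m=2(n+1-i)\le2n$, this coefficient is integral by (10). We conclude that
$$\operatorname{ord}\lambda(Xh)=1+\operatorname{ord}\kappa(h)\ge1\qquad(m+p=\mu).\tag{17}$$

*Step 3.* By Lemma 5, $p^{2j}y_j\in U\Lambda$. So by (7) we can write, in $H$,
$$p^{2j}y_j=\rho\sum_{m\ge1}(-p)^mh^{(m)}\tag{18}$$
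with each $h^{(m)}$ symmetric. There is no term $m=0$, because $y_j\in D$ has no $\omega_0$-component. Expand
$$\rho=1+p^{p-2}X+\sum_{e\ge2p}\rho_e,$$
where $\rho_e$ is homogeneous of degree $e$ and $\operatorname{ord}\rho_e\ge\max(2p-4,e/2)$. Apply $\lambda$ to (18) and work modulo $p^\mu$.

* The terms $p^m\lambda(h^{(m)})$ vanish, by (16).
* The terms $p^m\lambda(\rho_eh^{(m)})$ vanish, again by (16). If $m+e<p^2$, their valuation is at least $2p-3$. Otherwise it is at least $(m+e)/2+1-\log_p(m+e)>2p$.
* The terms $p^{m+p-2}\lambda(Xh^{(m)})$ with $m+p<\mu$ are zero, by Step 2.
* Those with $m+p>\mu$ also vanish. Indeed, $X=f^p-pQ$ with $Q\in R$ symmetric. By (2), $f^ph^{(m)}$ is an integer multiple of $h^{(m)}$ in $H$. Now apply (16) to $h^{(m)}$ and to $Qh^{(m)}$.

One term remains:
$$p^{2j}\lambda(y_j)\equiv p^{\mu-2}\lambda\bigl(Xh^{(\mu-p)}\bigr)\pmod{p^\mu}.$$
By (17),
$$\operatorname{ord}\lambda(y_j)\ge\mu-1-2j=p-1+2(n+1-i-j).$$

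Suppose $i+j=n+1$, so that $\mu-p=2j$. Apply $\mathrm{pr}$ to (18), and compare the coefficients of $y_j$ modulo $p^{2j+1}$. This gives $\kappa(h^{(2j)})\equiv1\pmod p$. So the last inequality is an equality, and (15) is proved. ∎

Let $P$ be the least prime greater than $k/2$, and put $J=(k-1-P)/2$. Then $1\le J\le r$.

**Proposition 10.** *The levels $2,4,\dots,2J$ belong to $A$.*

*Proof.* Suppose not, and let $m$ be the least level outside $A$, so that $4\le m\le2J$. Proposition 9 has two consequences.

(a) Let $p$ be the largest prime $\le k-1-m$. Then $p\ge P$, and minimality of $m$ forces $k+1-p-m\ge m$. So $k/2<p\le k+1-2m$, and the next prime is at least $p+m$.

(b) There are no twin primes $p,p+2$ with $k/2<p\le k-1-m$. Otherwise $m$, $k+1-p-m$ and $m-2$ would lie in one block.

Let $k>200$. There is a prime $q$ with $k/4<q\le9k/32$. Proposition 8 at $q$ gives $m>k-3q\ge5k/32$. But (a) and §2.5 give $m\le p/8<k/8$, a contradiction.

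Let $k\le200$. The first prime gap longer than $6$ starts at $89$, and no gap starting below $200$ is longer than $14$. So (a) gives $m\le6$ for $k\le102$, and $m\le14$ in general. Then (b) is contradicted as follows.

| $k$ | 18–20 | 24–32 | 36–56 | 58–80 | 82–116 | 118–200 |
|---|---|---|---|---|---|---|
| $p$ | 11 | 17 | 29 | 41 | 59 | 101 |

For $k=10,14$ we have $J=1$, and there is nothing to prove. For $k=12,16,22,34$, the prime $k-5$ links the levels $2$ and $4$. This settles $k=12,16$, where $J=2$. For $k=22$, the prime $13$ links $4$ and $6$. For $k=34$, the prime $23$ links $2$ and $10$, and the prime $19$ links $10$ and $6$. ∎

## 8. Even $k$: the prime 3

It remains to treat the levels close to $(k+1)/2$. For $k=12$ we have $J=r$ and are done, so assume $k\neq12$. In this section $p=3$ and $\nu=\lfloor k/6\rfloor$. We have
$$2J+2=k+1-P>(k+1)/3\qquad(k\ne14).\tag{19}$$
This follows from $P<3k/5$ when $k\ge50$, and by inspection for smaller $k$.

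**Lemma 11.** *Let $\alpha$ be an eigenvalue of Frobenius on $H_{\rm rig}$ of weight $k+1$. Then $\alpha$ or $3^{k+1}/\alpha$ has valuation less than $2J+2$.*

*Proof.* In characteristic $3$, the Kloosterman sum at $a$ is minus the trace of Frobenius of the elliptic curve $y^2=x^3+x^2-a$, whose $j$-invariant is $1/a$ [KL]. So for even $k$, the sheaf $\operatorname{Sym}^k\mathrm{Kl}_2$ is the usual modular sheaf on the $j$-line, with the supersingular point removed. That point contributes only eigenvalues of weight $k$. By Eichler–Shimura and Deligne,
$$\alpha+3^{k+1}/\alpha=a_3(F)$$
for a cuspidal eigenform $F$ of level $1$ and weight $k+2$.

The mod $3$ representation of $F$ is reducible [Se]. By [BL, Thm 1.1.1], if $\operatorname{ord}a_3(F)>\lfloor(k+1)/3\rfloor$, then its semisimplified restriction to $G_{\mathbb Q_3}$ is the same as for $a_3=0$. That representation is induced from the $(k+1)$-th power of a fundamental character of level $2$, and it is irreducible because $4\nmid k+1$. Hence $\operatorname{ord}a_3(F)\le(k+1)/3$, and (19) finishes the proof for $k\ne14$.

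For $k=14$, the only form is $F=\Delta E_4$. It has $a_3=-3348=-2^2\cdot3^3\cdot31$, and $3<2J+2=4$. ∎

There are $\nu$ indices $a$ for which $c_a$ is a positive multiple of $3$. Divide them into two classes according to the parity of $a$. Each class has at most $\lceil\nu/2\rceil$ elements.

**Lemma 12.** *There is a constant $C\ne0$ such that $\delta_a\circ U=(-1)^aC\,\delta_a$ for all these $a$.*

*Proof.* The series $\hat I,\hat K$ converge for $|t|>|\varpi|$. Work over the Robba ring of the annuli $|\varpi|<|t|<|\varpi|+\varepsilon$. There $\mathcal V$ is the direct sum of two connections of rank one, with generators $e'_\pm=t^{-1/2}e_\pm$ and solutions $t^{-1/2}\exp(\pm t)$. They are not isomorphic, and $t\mapsto-t$ exchanges their generators.

The Frobenius lift is $\sigma(t/2)=-(t/2)^3/3$, and $\exp(\sigma t-t)$ is a unit of the Robba ring. By horizontality, the Frobenius structure must have the form
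$$\sigma^*e'_\pm\longmapsto\gamma_\pm\,t^{-1}\exp\bigl(\pm(\sigma t-t)\bigr)\,e'_\pm$$
with nonzero constants $\gamma_\pm$. It is defined over the $z$-line, so it commutes with $t\mapsto-t$. Hence $\gamma_-=-\gamma_+$.

When $3\mid c_a$, the $a$-th summand of $\operatorname{Sym}^k\mathcal V$ is a trivial connection. Frobenius acts on its one-dimensional $H^1$ by a fixed constant times $\gamma_+^a\gamma_-^{k-a}=(-1)^a\gamma_+^k$. The restriction map to this $H^1$ sends $h$ to the constant term of $\exp(c_at)[h]_a$, which is $\binom ka\delta_a(h)$. ∎

**Lemma 13.** *The functionals $\delta_a$ in one parity class are linearly independent on $\langle\omega_1,\dots,\omega_J\rangle$.*

*Proof.* Let the class have $s\ge1$ elements, and index them by $y=c_a/3$. Then
$$\hat I^a\hat K^{k-a}=(\hat I\hat K)^{k/2}\exp(y\ell)=\sum_{n,i}\eta_{n,i}\,y^it^{-n},\qquad \ell=\tfrac32\log(\hat I/\hat K).$$
The series $\hat I\hat K$ is even and integral. The series $\ell=\sum\ell_nt^{-n}$ is odd, with $\operatorname{ord}\ell_n\ge1-\operatorname{ord}n$. Thus $\eta_{n,i}=0$ unless $i\le n$ and $n+i$ is even. Moreover,
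$$n+\operatorname{ord}\eta_{n,i}\ge\tfrac58(n+i)+\tfrac12\qquad(n\ge1),\tag{20}$$
with strict inequality if $i=0$. For $i=0$ this is clear, as then $n\ge2$. For $i\ge1$ it follows from $\operatorname{ord}(i!)\le(i-1)/2$ and from
$$n'+\tfrac12-\operatorname{ord}n'\ge\tfrac58(n'+1)\qquad(n'\ge1\text{ odd}).$$

Suppose a nontrivial combination $\sum w_y\delta_y$ kills $\omega_1,\dots,\omega_J$. Put $b_N=\sum_yw_yy^N$ for $N\equiv k/2\pmod 2$. By (12),
$$b_N=-\sum_{n\ge1}\sum_i\frac{3^n\eta_{n,i}}{(N+1)\cdots(N+n)}\,b_{N+n+i}\qquad\Bigl(\frac k2-2J\le N\le\frac k2-2\Bigr).\tag{21}$$

The sequence $b_N$ satisfies a monic integral recurrence of order $s$ in steps of $2$, whose roots $y^2$ are distinct and nonzero. So the minimum of $\operatorname{ord}b_N$ over $N\ge k/2-2J$ is finite, and is attained among the first $s$ terms. Say it is attained at $N_0$. Then
$$N_0\le k/2-2L_0,\qquad L_0:=J-s+1.$$
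We have $L_0\ge1$ in each of the three cases listed below.

Start at $N_0$. Repeatedly pass from $N$ to the index $N+n+i$ of a term of least valuation in (21). Stop on reaching an index $N_0+2L\ge k/2$; then $L\ge L_0$. The denominators used along the way are distinct integers in $(N_0,N_0+2L]$. By (20), (13) and the bound $\operatorname{ord}((2L-1)!)\le L-1$,
$$0\ge\operatorname{ord}b_{N_0}-\operatorname{ord}b_{N_0+2L}\ge\tfrac54L+\tfrac12-\bigl(L-1+\lfloor\log_3(N_0+2L)\rfloor\bigr).$$
That is,
$$L+6\le4\lfloor\log_3(N_0+2L)\rfloor.\tag{22}$$

For $L\ge7$ we have $3^{(L+6)/4}>30L/7$. So (22) fails if $L\ge7$ and $N_0+2L\le30L/7$. It also fails whenever $L\ge3$ and $N_0\le13$: for $L\le6$ its right side is at most $8$, and for $L\geq7$ the previous condition holds.

* If $k\ge52$, then $J>k/5-1/2$ and $s\le k/12+1/2$. So $L_0>7k/60>6$, and $N_0+2L\le k/2+2(L-L_0)<30L/7$. This contradicts (22).
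* If $20\le k\le50$, inspection gives $L_0\ge3$ and $k/2-2L_0\le13$. This also contradicts (22).
* If $k=10,14,16,18$, then $(J,\lceil\nu/2\rceil)=(1,1),(1,1),(2,1),(3,2)$ respectively, so $N_0\le5$. Then (22) forces $N_0=5$ and $L=2$, with equality in all the estimates above. But if the last step has $i=0$, then (20) is strict. If it has $i>0$, the factor $9$ does not occur in any denominator. So equality is impossible. ∎

*End of the proof of Proposition 4.* By Lemma 7, $\delta_a=\langle d_a,\cdot\rangle$ for some $d_a\in W$. By Lemma 12, the $d_a$ are eigenvectors of $U$, with opposite eigenvalues for the two parity classes. By Lemma 13 they are independent, so they form a basis of $W$. Lemma 13 then shows that *no eigenvector of $U$ in $W$ is orthogonal to all of $\omega_1,\dots,\omega_J$.*

Let $B$ be the orthogonal complement of $\sum_iU^iA$. It is a sum of blocks, and it is stable under $U$ and $\mathcal N$. By Proposition 10, $B$ is orthogonal to $\omega_1,\dots,\omega_J$. Hence $B\cap W=0$, and so $\mathcal NB=0$.

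By (E) and (9), $B$ is pure of weight $k+1$ and embeds in $H_{\rm rig}$. Suppose $B\ne0$. As $B$ is self-dual, Lemma 11 gives a $\varphi$-stable line in $B$ of slope less than $2J+2$. On the other hand, Proposition 10 gives $B\subset F^{2J+2}D$. This contradicts the weak admissibility of the filtered $(\varphi,\mathcal N)$-module $D$. Therefore $B=0$.

So $U$ permutes the blocks transitively. If there are $b$ blocks, then $b$ divides both $r=d/2$ and $\nu=\operatorname{rank}\mathcal N$. Also $bJ\le r$, by Proposition 10.

For $k\ge16$, (19) gives $2J>(k-5)/3\ge(k-2)/4\ge r$, so $b=1$. For $k=10$ and $k=14$, the pair $(r,\nu)$ is $(2,1)$ and $(3,2)$ respectively, so again $b=1$. ∎

This completes the proof of Theorem 1.

## 9. Proofs of the corollaries

*Corollary 2.* The algebra of formal periods is the coordinate ring of the $G_k$-torsor of tensor isomorphisms between the de Rham and Betti fibre functors [HM, Ch. 13]. This torsor is a closed subscheme of the scheme of similitudes between the two realizations of $M_k$. In the bases of [FSY2], the latter scheme is the spectrum of the displayed algebra. It is a torsor under the full similitude group, so the two schemes coincide by Theorem 1. The period conjecture for $M_k$ is the statement that evaluation of this algebra at $\bigl(\mathsf P_k,(-2\pi\sqrt{-1})^{k+1}\bigr)$ is injective. ∎

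*Corollary 3.* The Lie algebra of the group is the sum of the weight line and a reductive subalgebra $\mathfrak g$ of $\prod_{k\in\Sigma}\mathfrak h_k$, where $\mathfrak h_k$ is $\mathfrak{so}_d$ or $\mathfrak{sp}_d$. By Theorem 1, $\mathfrak g$ surjects onto each $\mathfrak h_k$. The only nonzero abelian factor is $\mathfrak h_5$.

Suppose $\mathfrak g$ is a proper subalgebra. By the Goursat–Ribet lemma, there are two simple factors, belonging to different $k$, in whose product the image of $\mathfrak g$ is the graph of an isomorphism. This isomorphism respects the Hodge gradings.

By §2.1, the Hodge cocharacter takes the following $r$ values on the simple roots of $\mathfrak h_k$, for $k\ge6$.

| $k\bmod 4$ | 3 | 2 | 1 | 0 |
|---|---|---|---|---|
| values | $2,\dots,2,2$ | $2,\dots,2,3$ | $2,\dots,2,4$ | $2,\dots,2,5$ |

The only possible coincidence is between $\mathfrak h_7$ and the simple factor of $\mathfrak h_9=\mathfrak{so}_4$ with value $2$. But $G_9=\mathrm{GO}_4$ contains an element that exchanges the two simple factors. Conjugating by a lift of it would identify $\mathfrak h_7$ with the factor of value $4$ as well, which is impossible. So $\mathfrak g=\prod\mathfrak h_k$. ∎
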